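\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Example}[Lemma]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\fpr}{fpr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title{The number of transitive permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $\Sym(n)$ has at most $2^{(1/(8\pi)+o(1))n^2/\log_2 n}$ transitive subgroups, and that this bound is attained when $n$ is a power of $2$. The previous upper bound was $2^{O(n^2/\sqrt{\log n})}$. We also find the exact constant in the exponent along the powers of each fixed prime.
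\end{abstract}

\section{Introduction}
Listing the transitive groups of a given degree is one of the oldest problems in group theory. The lists now reach degree $48$, where there are $195\,826\,352$ conjugacy classes \cite{HRT}. Here we determine how quickly they can grow.

Write $f(n)$ for the number of transitive subgroups of $\Sym(n)$, and take logarithms to the base $2$. Roney-Dougal and Tracey \cite{RDT} have proved Pyber's conjecture that $\Sym(n)$ has $2^{n^2/16+o(n^2)}$ subgroups in all. For transitive subgroups, even the order of magnitude of the exponent has been unknown. There are positive constants $a$ and $b$ with
\begin{equation}\label{old}
\frac{an^2}{\log n}\le\log f(n)\le\frac{bn^2}{\sqrt{\log n}}.
\end{equation}
The lower bound holds when $n$ is a large power of $2$, and comes from the groups of Kov\'acs and Newman \cite{KN}; see Pyber \cite{Pyb}. The upper bound holds for all $n\ge2$, and was proved by Lucchini, Menegazzo and Morigi \cite{LMM} in 2000. It is the bound quoted in \cite{RDT}, and we know of no improvement. (The recent papers \cite{XZ} and \cite{SX} count much smaller families, namely minimally transitive groups and their orbital partitions.)

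We show that the lower bound in \eqref{old} has the correct order, and we find the constant. For a prime $p$, set
$$\gamma_p:=\frac{3(\log p)^2}{2\pi p^2(p^2-1)}.$$
The largest of these numbers is $\gamma_2=1/(8\pi)$.

\begin{Theorem}\label{Main}
\begin{enumerate}[(i)]
\item As $n$ tends to infinity through all positive integers,
$$\log f(n)\le\left(\frac1{8\pi}+o(1)\right)\frac{n^2}{\log n}.$$
\item As $n$ tends to infinity through the powers of a fixed prime $p$,
$$\log f(n)=(\gamma_p+o(1))\frac{n^2}{\log n}.$$
\end{enumerate}
In particular, the constant in (i) is best possible.
\end{Theorem}

A subgroup of $\Sym(n)$ has at most $n!$ conjugates, so the theorem also holds for conjugacy classes. Since there is a power of $2$ between $n/2$ and $n$, we obtain:

\begin{Corollary}
Up to permutation isomorphism, there are $2^{\Theta(n^2/\log n)}$ transitive groups of degree at most $n$.
\end{Corollary}

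Most of the work concerns $p$-groups, which we must allow to be intransitive.

\begin{Definition}
For a prime $p$, an integer $k\ge1$ and a multiple $n$ of $p^k$, let $f_p(n,k)$ be the number of $p$-subgroups of $\Sym(n)$ whose orbits all have length at least $p^k$.
\end{Definition}

\begin{Theorem}\label{pTheorem}
\begin{enumerate}[(i)]
\item For fixed $p$, we have $\log f_p(n,k)\le(\gamma_p+o(1))\,n^2/\log(p^k)$ as $k\to\infty$, uniformly in $n$.
\item There is an absolute constant $C$ such that, for all $p$, $k$ and $n$,
$$\log f_p(n,k)\le C\,\frac{(\log p)^2}{p^2}\cdot\frac{n^2}{\log(p^k)}+Cn\log n.$$
\end{enumerate}
\end{Theorem}

Example \ref{Ex} shows that equality holds in (i).

Our starting point is the method by which Tracey \cite[Section 4]{Tra}, building on Bryant, Kov\'acs and Robinson \cite{BKR}, bounds the number of generators of a submodule of an induced module. Each element is given a \emph{height} in a product of chains. The group action moves heights monotonically, so the number of generators is controlled by the size of an antichain. This yields $O(n/\sqrt{\log n})$ generators for a transitive group. Allowing $O(n)$ bits for each generator leads to the upper bound in \eqref{old}.

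We use heights to save a second factor of $\sqrt{\log n}$, this time in the cost of each generator. Inside a $p$-group $G$ we find a subgroup $H$ with a short description, such that every element of the ambient Sylow subgroup which conjugates $H$ into $G$ nearly normalises $H$. The heights of such elements, other than the heights of $H$, nearly form an antichain. This restricts both the number of steps from $H$ to $G$ and the number of choices at each step.

The greedy construction of $H$ is modelled on the container method of Kleitman and Winston \cite{KW}, in the two-stage form used for antichains in \cite{BMT}. Theorem \ref{pTheorem} may thus be compared with Kleitman's estimate \cite{Kle} for the number of monotone Boolean functions. For exact normalisers of transitive groups, an index bound of the relevant order, $2^{O(n/\sqrt{\log n})}$, is due to Guralnick, Mar\'oti and Pyber \cite{GMP}.

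When $n$ is far from being a prime power, we restrict induced modules to subgroups of coprime order, as in \cite{LMM} and \cite{Tra}. The Sylow subgroups used there may save only a factor of order $\log n$, which is too little for Theorem \ref{Main}. We replace them by the following subgroups.

\begin{Theorem}\label{Coprime}
There is an absolute constant $c>0$ with the following property. If a finite group $G$ acts transitively on $s$ points and $p$ is prime, then $G$ has a $p'$-subgroup with at most $s\exp\bigl(-c(\log(s/s_p))^{1/8}\bigr)$ orbits.
\end{Theorem}

Section 2 collects the results that we quote. Theorem \ref{Coprime} is proved in Section 3. Section 4, the core of the paper, is independent of Sections 2 and 3 and contains the proof of Theorem \ref{pTheorem}. We deduce Theorem \ref{Main} in Section 5. The classification of finite simple groups is needed for Theorems \ref{Main} and \ref{Coprime}, but not for Theorem \ref{pTheorem}.

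\medskip
\noindent{\bf Notation:} All groups are finite. We write $s_p$ for the $p$-part of an integer $s$, and $A\ll B$ for $A=O(B)$. Implied constants are absolute unless a prime has been declared fixed. Permutations act on the left, and we set $H^x:=x^{-1}Hx$ and $[g,h]:=g^{-1}h^{-1}gh$.

\section{Preliminaries}
\subsection{Normal series in transitive groups}
Let $G$ be transitive of degree $n\ge2$. A maximal chain of block systems gives primitive components $R_1,\dots,R_t$, which we number from the top. Let $r_j$ be the degree of $R_j$, and put $s_j:=r_1\cdots r_{j-1}$. Thus $R_j$ is induced by the stabiliser of a block in a system of $s_j$ blocks, and $s_{t+1}=n$.

Applying \cite[Lemma 5.8]{Tra} at each level gives a normal series of $G$ with one factor, possibly trivial, for each factor in a chief series of each $R_j$. By \cite[Theorem 2.10]{Pyb}, the composition length of $R_j$ is $O(\log r_j)$. We record the outcome.

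\begin{Lemma}[\cite{Tra}, \cite{Pyb}]\label{Series}
The group $G$ has a normal series whose non-trivial factors are of the following kinds.
\begin{enumerate}[(i)]
\item There are $O(\log n)$ nonabelian chief factors of $G$.
\item Every other factor belongs to some level $j$, and is a submodule of an induced module $U\uparrow_H^G$. Here $|G:H|=s_j$, and $U$ is an $H$-module over a field of prime order. At level $j$, the dimensions of the modules $U$ have sum $O(\log r_j)$.
\end{enumerate}
\end{Lemma}

To generate $G$, it suffices to lift module generators of each abelian factor, together with two generators of one simple direct factor of each nonabelian factor. This follows by induction down the series. For the abelian factors we use the following observation, taken from the proofs of \cite[Lemma 4]{LMM} and \cite[Theorem 4.24]{Tra}.

\begin{Lemma}\label{Maschke}
Let $U$ be an $\F_q[H]$-module, where $H\le G$ and $q$ is prime. If some $q'$-subgroup $Q$ of $G$ has $\kappa$ orbits on the cosets of $H$, then each submodule of $U\uparrow_H^G$ is generated by $\kappa\dim U$ elements.
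\end{Lemma}
\begin{proof}
As a $Q$-module, $U\uparrow_H^G$ is generated by one copy of $U$ from each orbit. It is also semisimple, so each of its submodules is a quotient of it.
\end{proof}

We shall also use the fact that a $p'$-subgroup $X/N$ of a quotient $G/N$ is the image of a $p'$-subgroup of $G$. Indeed, a minimal supplement $Y$ to $N$ in $X$ satisfies $Y\cap N\le\Phi(Y)$, and every prime dividing $|Y|$ divides $|Y/\Phi(Y)|$.

\subsection{Characters and subgroups of simple groups}
\begin{Theorem}\label{Quoted}
\begin{enumerate}[(i)]
\item {\rm(\cite{Roi})} There are constants $b>0$ and $0<\theta<1$ such that, if $m\ge5$ and $g\in\Sym(m)$ moves $z$ points, then
$$|\chi_\lambda(g)|/\chi_\lambda(1)\le\max\{\lambda_1/m,\lambda_1'/m,\theta\}^{bz}$$
for each partition $\lambda$ of $m$, with conjugate $\lambda'$.
\item {\rm(\cite[Theorem 5.2A]{DM})} Let $m$ be large and let $1\le q\le m/4$. A proper subgroup of $\Alt(m)$ of index less than $\binom mq$ stabilises a non-empty set of fewer than $q$ points.
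\item {\rm(\cite{Glu}, \cite{LS})} Let $T$ be a simple group of Lie type over $\F_r$, and let $\chi$ be a non-trivial irreducible character of $T$. Then $|\chi(g)|/\chi(1)\ll r^{-1/2}$ for $1\ne g\in T$. If $T$ is classical of untwisted rank $l$, then $\chi(1)\gg r^l$.
\end{enumerate}
\end{Theorem}

\section{Coprime subgroups with few orbits}
For a group $Q$ acting on $\Omega$, let $\tau(Q,\Omega)$ be the number of orbits divided by $|\Omega|$. This is the average over $g\in Q$ of the proportion $\fpr(g)$ of points fixed by $g$. Neither quantity decreases when we pass from a transitive action of an overgroup of $Q$ to its action on a system of blocks.

\subsection{Direct products of nonabelian simple groups}
\begin{Lemma}\label{Simple}
There is an absolute constant $c_1>0$ such that, for each prime $p$, each nonabelian simple group $T$ has a $p'$-subgroup $Q$ satisfying
$$\tau(Q,\Omega)\le\exp\bigl(-c_1(\log|\Omega|)^{1/4}\bigr)$$
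for every transitive $T$-set $\Omega$.
\end{Lemma}
\begin{proof}
Put $t:=|\Omega|$; we may assume that $t>1$. Any $Q\neq1$ satisfies $\tau(Q,\Omega)\le1-1/t$. Since $c_1$ may be decreased, it is enough to find a non-trivial $Q$ for which the bound holds up to a constant factor. In particular, we may ignore finitely many groups $T$.

\smallskip
\noindent\emph{Alternating groups.} Let $T=\Alt(m)$, with $m$ large. Choose a prime $q\ne p$ between $\sqrt m$ and $4\sqrt m$, and let $Q$ be generated by $\lfloor m/q\rfloor$ disjoint $q$-cycles.

Suppose that $\log t\le(\log m)^2$. By Theorem \ref{Quoted}(ii), $\Omega$ maps onto the set of $j$-subsets of $\{1,\dots,m\}$, for some $1\le j<q$. An element of $Q$ which stabilises a $j$-subset fixes it pointwise. Hence
$$\tau(Q,\Omega)\le\tau(Q,\{1,\dots,m\})\le1/q+q/m\ll2^{-\sqrt{\log t}/2}.$$

Suppose instead that $\log t>(\log m)^2$, and put $j:=\lfloor\log t/(4\log m)\rfloor$. Then $\sqrt{\log t}\ll j\le m/4$. Induce the permutation character of $\Omega$ to $\Sym(m)$. The result is a transitive permutation character of degree $2t$, so it contains each $\chi_\lambda$ at most $\chi_\lambda(1)$ times. Every $\chi_\lambda$ with $\lambda_1\ge m-j$ occurs in the action on ordered $j$-tuples. The constituents with $\max\{\lambda_1,\lambda_1'\}\ge m-j$ therefore have total degree at most $2m^{2j}\le2\sqrt t$.

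Applying Theorem \ref{Quoted}(i) to the other constituents gives $\fpr(g)\ll t^{-1/2}+e^{-c'j}$ whenever $g$ moves at least $m/2$ points, where $c'>0$ is absolute. The proportion of elements of $Q$ moving fewer points is exponentially small in $\sqrt m$. Since $\sqrt m\ge(\log t)^{1/4}$, the bound follows.

\smallskip
\noindent\emph{Groups of Lie type.} Let $T$ be defined over $\F_r$. Decomposing the permutation character gives
\begin{equation}\label{ratio}
\tau(Q,\Omega)\le\frac1t+\frac1{|Q|}+\max_{\chi\ne1,\ 1\ne g\in Q}\frac{|\chi(g)|}{\chi(1)}.
\end{equation}
If the rank is bounded, then $\log t\ll\log r$. Take $Q$ to be a maximally split torus if $p$ divides $r$, and a Sylow subgroup in the defining characteristic otherwise. Then $|Q|\gg r$, and \eqref{ratio} and Theorem \ref{Quoted}(iii) give the result.

We may now assume that $T$ is classical, of untwisted rank $l$, and that its natural module has large dimension $d$ over $\F_{r^u}$. Here $u=2$ for unitary groups and $u=1$ otherwise. Consider the two integers $e\in[d-5,d-2]$ which are odd in the unitary case and even in the other cases. Let $z_e$ be the largest divisor of $r^{ue}-1$ coprime to $r^i-1$ for all $1\le i<ue$. The two numbers $z_e$ are coprime, so we may choose $e$ with $p\nmid z_e$. The standard estimates for cyclotomic polynomials give
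$$z_e\ge\frac{\Phi_{ue}(r)}{ue}\ge\frac{r^{\varphi(ue)}}{4ue}\ge r^{\sqrt d}.$$

Choose an $e$-dimensional subspace, nondegenerate if there is a form, and of minus type if the form is quadratic. Its isometry group (or general linear group) contains a Singer cycle. This has order $r^e-1$ in the linear case, $r^e+1$ in the unitary case, and $r^{e/2}+1$ otherwise. Let $Q$ be its subgroup of order $z_e$, acting trivially on a complement, which we take to be the perpendicular space if there is a form. As $z_e$ is coprime to $2(r^2-1)$, we may regard $Q$ as a subgroup of $T$.

Each $1\ne g\in Q$ is irreducible on the $e$-space. Its centraliser in the full isometry group is therefore the product of the Singer cycle and a group of dimension at most $5$. Thus $|\chi(g)|^2\le|C_T(g)|\le r^{l+O(1)}$. By Theorem \ref{Quoted}(iii), the last term of \eqref{ratio} is at most $r^{-l/2+O(1)}$. Hence $\tau(Q,\Omega)\le1/t+2r^{-\sqrt d}$, which suffices because $\log t\ll d^2\log r$.
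\end{proof}

\begin{Corollary}\label{Power}
Lemma \ref{Simple} holds, with the same constant, for direct products $T_1\times\dots\times T_m$ of nonabelian simple groups.
\end{Corollary}
\begin{proof}
Let a group act transitively on $\Omega$, and let $g$ be a uniformly random element of a uniformly random conjugate of a subgroup $Q$. For $x,y\in\Omega$, the probability that $gy=x$ is at most $\tau(Q,\Omega)$, with equality when $x=y$.

Now take $Q:=Q_1\times\dots\times Q_m$, with $Q_i\le T_i$ as in Lemma \ref{Simple}. Then $g=g_1\cdots g_m$, where the $g_i$ are independent. Let $\Omega_i$ be the orbit of $x$ under $T_1\times\dots\times T_i$, with $\Omega_0=\{x\}$. The group $T_i$ is transitive on the $t_i:=|\Omega_i|/|\Omega_{i-1}|$ translates of $\Omega_{i-1}$ in $\Omega_i$. If $gx=x$, then $g_i\cdots g_mx\in\Omega_{i-1}$ for every $i$. Revealing $g_m,\dots,g_1$ in turn, we obtain
$$\tau(Q,\Omega)\le\prod_i\exp\bigl(-c_1(\log t_i)^{1/4}\bigr)\le\exp\bigl(-c_1(\log|\Omega|)^{1/4}\bigr).\qedhere$$
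\end{proof}

\subsection{The proof of Theorem \ref{Coprime}}
\begin{proof}[Proof of Theorem \ref{Coprime}]
Put $L:=\log(s/s_p)$. If $L=0$ there is nothing to prove, so assume that $L\ge1$. Let $1=N_0<\dots<N_l=G$ be a chief series, and let $t_j$ be the number of $N_{j-1}$-orbits in an $N_j$-orbit. Then $\prod_jt_j=s$. Let $J$ be the set of those $j$ for which $t_j$ has a prime divisor $q_j\ne p$.

Suppose that $|J|\le\sqrt L$. Then $\log t_j\ge\sqrt L$ for some $j\in J$. Consider the action of $N_j/N_{j-1}$ on the set of $N_{j-1}$-orbits. If this group is abelian, then it is a $p'$-group with $\tau=1/t_j\le2^{-\sqrt L}$. Otherwise, Corollary \ref{Power} gives a $p'$-subgroup with $\tau\le\exp(-c_1L^{1/8})$. In either case, lifting to a $p'$-subgroup of $G$ proves the theorem.

Suppose that $|J|>\sqrt L$. We construct subgroups $G=S_l\ge\dots\ge S_0$ such that $N_j\le S_j$ and $S_j/N_j$ is a $p'$-group. Given $S_j$, let $Y_j/N_{j-1}$ be a Sylow $q_j$-subgroup of $N_j/N_{j-1}$ if $j\in J$, and put $Y_j:=N_{j-1}$ otherwise. By the Frattini argument, $N_{S_j}(Y_j)/Y_j$ maps onto $S_j/N_j$. Let $S_{j-1}/Y_j$ be a $p'$-subgroup of it which still maps onto $S_j/N_j$.

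Then $S_0$ is a $p'$-group. Also $S_0N_{j-1}=S_{j-1}$, so $Y_j\le(S_0\cap N_j)N_{j-1}$. If $j\in J$, then $Y_j$ stabilises no $N_{j-1}$-orbit, since $q_j$ divides $t_j$. Each orbit of $S_0\cap N_j$ then contains at least two orbits of $S_0\cap N_{j-1}$. Hence every $S_0$-orbit has length at least $2^{|J|}>2^{\sqrt L}$, and the proof is complete.
\end{proof}

\section{Counting $p$-groups with long orbits}
\subsection{Down-sets in products of chains}
Let $\Lambda_m:=\{0,\dots,p-1\}^m$, with the componentwise partial order. We number the coordinates $0,\dots,m-1$, write $e_j$ for the unit vectors, and regard $\Lambda_j$ as a subset of $\Lambda_m$ for $j<m$ by appending zeros. The \emph{lower covers} of $\alpha$ are the vectors $\alpha-e_j$ with $\alpha_j\ge1$. A \emph{down-set} is a subset which contains the lower covers of all its members.

\begin{Definition}
Given a real number $K\ge0$ and a down-set $\cD\subseteq\Lambda_m$, let $\cD^+$ be the set of those $\alpha\in\Lambda_m$ which have at most $K$ lower covers outside $\cD$.
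\end{Definition}

The set $\cD^+$ contains $\cD$. It is a down-set, because if $\beta\le\alpha$ and the lower cover $\beta-e_j$ lies outside $\cD$, then so does $\alpha-e_j$. When $K=0$, the set $\cD^+\setminus\cD$ is an antichain. We shall see that it obeys the same asymptotic bound for much larger $K$. Put
$$\sigma^2:=\frac{p^2-1}{12},\qquad Z(\alpha):=\sum_{j<m}\left(\frac{p-1}2-\alpha_j\right),\qquad I(\cD):=\sum_{\alpha\in\cD}Z(\alpha).$$
For uniformly random $\alpha\in\Lambda_m$, the variable $Z$ has mean $0$ and variance $m\sigma^2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
I(\cD)\le\sigma\sqrt{m\,p^m|\cD|}.
\end{equation}
For fixed $p$, the central limit theorem gives
\begin{equation}\label{CLT}
I(\cD)\le I_m:=\sum_{Z(\alpha)>0}Z(\alpha)=(1+o(1))\,p^m\sigma\sqrt{m/(2\pi)}.
\end{equation}

The next proof adapts the usual formula for the total influence of a monotone Boolean function.

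\begin{Lemma}\label{Boundary}
Let $m$ be larger than a suitable absolute constant, and let $K\le4m^{3/4}$. Then every down-set $\cD\subseteq\Lambda_m$ satisfies
$$|\cD^+\setminus\cD|\le\frac{I(\cD)}{\sigma^2(m-9m^{3/4})}+p^me^{-\sqrt m/2}\ll\frac{p^m}{\sqrt m}.$$
\end{Lemma}
\begin{proof}
Put $w(a):=a(p-a)/2$, so that $\sum_{0\le x<a}((p-1)/2-x)=w(a)$. Each line parallel to $e_j$ meets $\cD$ in an initial segment, and $w(0)=w(p)=0$. Summing over all such lines and all $j$, we get
\begin{equation}\label{flow}
I(\cD)=\sum_{\alpha\in\Lambda_m\setminus\cD}\ \sum_{j\,:\,\alpha-e_j\in\cD}w(\alpha_j).
\end{equation}
On $\{0,\dots,p-1\}$, the function $w$ has mean $\sigma^2$ and takes values in $[0,2\sigma^2]$. By Hoeffding's inequality, all but at most $p^me^{-\sqrt m/2}$ vectors $\alpha$ satisfy $\sum_jw(\alpha_j)\ge\sigma^2(m-m^{3/4})$. Each such $\alpha$ in $\cD^+\setminus\cD$ contributes at least $\sigma^2(m-m^{3/4}-2K)$ to \eqref{flow}. This proves the first inequality, and the second follows from \eqref{CS}.
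\end{proof}

Lemma \ref{Boundary} is enough for the order of magnitude in Theorem \ref{pTheorem}. To obtain the constant, we must compare several down-sets.

\begin{Lemma}\label{Nested}
Fix $p$. Let $\cE$ and $\cC_0\supseteq\dots\supseteq\cC_{p-1}$ be down-sets in $\Lambda_m$. Suppose that $|\cE|\ge p^m/m$, and that $(\cC_a+\cE)\cap\Lambda_m\subseteq\cC_{a-1}$ for $1\le a<p$. Then $\sum_aI(\cC_a)\le(1+o(1))I_m$ as $m\to\infty$, uniformly in the down-sets.
\end{Lemma}
\begin{proof}
Let $\rho$ be a uniformly random permutation of the coordinates. We claim that if $\beta\in\Lambda_m$ has at most $2m^{2/3}$ non-zero entries, then $\rho\beta\in\cE$ with probability $1-o(1)$.

To see this we use the argument of Bollob\'as and Thomason \cite{BT}. Call a set $S$ of coordinates \emph{good} if $(p-1)\sum_{j\in S}e_j\in\cE$. Subsets of good sets are good. Let $h(\theta)$ be the probability that a $\theta$-random set, which contains each coordinate independently with probability $\theta$, is good. For $\alpha\in\cE$ the set $\{j:\alpha_j=p-1\}$ is good, so $h(1/p)\ge1/m$. Put $t:=\lceil m^{1/4}\rceil$ and $\theta:=1/(pt)$. The union of $t$ independent $\theta$-random sets is $\theta'$-random for some $\theta'\le1/p$. Hence $h(\theta)^t\ge h(\theta')\ge1/m$, and so $h(\theta)=1-o(1)$. A $\theta$-random set has more than $2m^{2/3}$ elements with probability $1-o(1)$. It follows that the support of $\rho\beta$ is good with probability $1-o(1)$, which proves the claim.

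By \cite{dB}, $\Lambda_m$ can be partitioned into symmetric chains. Reflecting each chain gives a bijection $\alpha\mapsto\alpha^*$ from $\{Z>0\}$ to $\{Z<0\}$, with $\alpha\le\alpha^*$ and $Z(\alpha^*)=-Z(\alpha)$. Let $\phi(\alpha)$ be the number of $a$ with $\alpha\in\cC_a$. For every $\rho$,
$$\sum_aI(\cC_a)=\sum_{Z(\alpha)>0}Z(\alpha)\bigl(\phi(\rho\alpha)-\phi(\rho\alpha^*)\bigr).$$
The difference in brackets is at most $p$. By hypothesis, it is at most $1$ if $\rho(\alpha^*-\alpha)\in\cE$. The entries of $\alpha^*-\alpha$ have sum $2Z(\alpha)$, so when $Z(\alpha)\le m^{2/3}$ the claim shows that the expected difference is at most $1+o(1)$. The remaining terms contribute at most $pm^{-2/3}\sum_\alpha Z(\alpha)^2=o(I_m)$.
\end{proof}

\begin{Definition}
A sequence of down-sets $\cD_i\subseteq\Lambda_i$, for $0\le i<\ell$, is \emph{closed} if the following holds. Whenever $j<i$, $\alpha\in\cD_i$, $\beta\in\cD_j$ and $\alpha+\beta-e_j\in\Lambda_i$, we have $\alpha+\beta-e_j\in\cD_i$.
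\end{Definition}

Here $\beta_j=0$, so the condition $\alpha+\beta-e_j\in\Lambda_i$ forces $\alpha_j\ge1$.

\begin{Proposition}\label{Total}
Let $\ell$ be larger than a suitable absolute constant, and let $K\le2\ell^{3/4}$. Let $\cD_i\subseteq\Lambda_i$ be down-sets for $0\le i<\ell$, and put $\Sigma:=\sum_i|\cD_i^+\setminus\cD_i|$.
\begin{enumerate}[(i)]
\item We have $\Sigma\ll p^{\ell-1}/\sqrt\ell$.
\item If $p$ is fixed and the sequence is closed, then $\Sigma\le(1+o(1))\,p^{\ell-1}/(\sigma\sqrt{2\pi\ell})$ as $\ell\to\infty$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Put $i_0:=\ell-1-\lceil\log\ell\rceil$. The terms with $i<i_0$ contribute at most $p^{i_0}\le p^{\ell-1}/\ell$. Lemma \ref{Boundary} applies to all the other terms, and (i) follows.

For (ii), put $\mu:=\sigma\sqrt{\ell/(2\pi)}$. By Lemma \ref{Boundary}, it suffices to prove that
\begin{equation}\label{goal}
\sum_{i\ge i_0}I(\cD_i)\le(1+o(1))\,p^{\ell-1}\mu.
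\end{equation}
If $|\cD_i|<p^i/i$, then $I(\cD_i)\le\sigma p^i$ by \eqref{CS}, and the sum of all such terms is negligible. We may therefore assume that some $j\ge i_0$ has $|\cD_j|\ge p^j/j$, take the least such $j$, and discard the terms with $i<j$. By \eqref{CLT}, $I(\cD_j)\le(1+o(1))p^j\mu$.

Let $i>j$. Fix a vector $\eta$ of values for the coordinates $j+1,\dots,i-1$, and put
$$\cC_a:=\{\alpha\in\Lambda_j:(\alpha,a,\eta)\in\cD_i\}.$$
Since the sequence is closed, Lemma \ref{Nested} applies with $\cE=\cD_j$. There are $p^{i-j-1}$ choices of $\eta$, and the coordinates $j,\dots,i-1$ contribute $O(\log\ell)$ to each value of $Z$. Hence
$$I(\cD_i)\le(1+o(1))\,p^{i-j-1}I_j+O(p^i\log\ell)=(1+o(1))\,p^{i-1}\mu.$$
As $p^j+\sum_{i=j+1}^{\ell-1}p^{i-1}\le p^{\ell-1}$, we obtain \eqref{goal}.
\end{proof}

\subsection{Heights in Sylow subgroups of symmetric groups}
In \cite{BKR} and \cite{Tra}, the height of an element of an induced module is the last position in its support. We use its leading monomial instead, because this also behaves well under commutators.

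Following Kaloujnine \cite{Kal}, realise a Sylow $p$-subgroup of $\Sym(p^\ell)$ as the group $P_\ell$ of permutations of $\F_p^\ell$ of the form
$$g:(x_i)_{0\le i<\ell}\longmapsto\bigl(x_i+g_i(x_0,\dots,x_{i-1})\bigr)_{0\le i<\ell}.$$
Each function $g_i$ is uniquely a linear combination of the monomials $x^\alpha$ with $\alpha\in\Lambda_i$. We order monomials lexicographically, the last variable being the most significant. The \emph{height} of $g\ne1$ is the pair $(i,\alpha)$, where $i$ is least with $g_i\ne0$, and $x^\alpha$ is the leading monomial of $g_i$.

The next lemma is the group version of the usual formula for the bracket of two monomial vector fields.

\begin{Lemma}\label{Bracket}
Let $g,h\in P_\ell$ have heights $(i,\alpha)$ and $(j,\beta)$, where $j<i$ and $\alpha+\beta-e_j\in\Lambda_i$. Then $[g,h]$ has height $(i,\alpha+\beta-e_j)$.
\end{Lemma}
\begin{proof}
The commutator fixes the coordinates $x_0,\dots,x_{i-1}$, and $[g,h]_i=g_i\circ h-g_i$. Regard $g_i$ as a polynomial in $x_{j+1},\dots,x_{i-1}$ whose coefficients are functions of $x_0,\dots,x_j$. Let $y$ be its leading monomial, and let $\phi$ be the coefficient of $y$. Since $h$ is triangular, composing with $h$ changes a monomial in $x_{j+1},\dots,x_{i-1}$ only by smaller ones. Thus $[g,h]_i$ involves no monomial larger than $y$, and the coefficient of $y$ in it is
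$$\phi(x_0,\dots,x_{j-1},x_j+h_j)-\phi(x_0,\dots,x_j).$$
Write $\phi=\psi x_j^{\alpha_j}+\cdots$, where $\psi$ is a function of $x_0,\dots,x_{j-1}$ and the dots denote lower powers of $x_j$. The displayed difference is then $\alpha_j\psi h_jx_j^{\alpha_j-1}+\cdots$, and $\alpha_j\ne0$ in $\F_p$. By hypothesis, the product of the leading monomials of $\psi$ and $h_j$ has all exponents less than $p$. The reductions $x_l^p=x_l$ only make monomials smaller, so this product is the leading monomial of $\psi h_j$.
\end{proof}

We fix the following notation for the rest of the section.
\begin{itemize}
\item Let $k$ be larger than the constant in Proposition \ref{Total}, and put $K:=2k^{3/4}$.
\item Let $P:=P_{\ell_1}\times\dots\times P_{\ell_r}\le\Sym(n)$, where $n=\sum_up^{\ell_u}$ and each $\ell_u\ge k$.
\item The \emph{height} of $1\ne g\in P$ is $(u,i,\alpha)$, where the $u$th component of $g$ is its first non-trivial component, and has height $(i,\alpha)$.
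\item For $H\le P$, let $\cD_{u,i}(H)$ be the set of those $\alpha$ for which $H$ has an element of height $(u,i,\alpha)$.
\end{itemize}

List the heights by increasing $u$, then increasing $i$, then decreasing monomial. The identity and the elements with height in a given terminal segment of this list form a subgroup. These subgroups make a chain from $P$ to $1$ in which every index is $p$. We deduce two facts.
\begin{enumerate}[(H1)]
\item A subgroup $H$ has exactly $\log_p|H|$ heights.
\item If $X\subseteq P$, and the elements $xy^{-1}$ with $x\ne y$ in $X$ have at most $N$ heights, then $|X|\le p^N$.
\end{enumerate}
For (H2), partition $X$ by the right cosets of each term of the chain in turn. A part can split only at one of the $N$ heights, and then into at most $p$ pieces.

\begin{Definition}
A subgroup $H$ of $P$ is \emph{full} if, for each $u$ and each $j<\ell_u$, the projection of $H$ to $P_{\ell_u}$ contains an element of height $(j,0)$.
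\end{Definition}

Every subgroup of $P$ containing a full subgroup is full.

\begin{Lemma}\label{Full}
\begin{enumerate}[(i)]
\item Each $p$-subgroup of $\Sym(n)$ with orbit lengths $p^{\ell_1},\dots,p^{\ell_r}$ is conjugate to a full subgroup of $P$.
\item If $H$ is full, then for each $u$ the sets $\cD_{u,i}(H)$ form a closed sequence of down-sets.
\end{enumerate}
\end{Lemma}
\begin{proof}
For (i) we may treat the orbits separately, so let $G$ be a transitive $p$-group of degree $p^\ell>1$. Choose $z\in Z(G)$ of order $p$. Its orbits are blocks of size $p$, and by induction on $\ell$ we can label these blocks suitably by $\F_p^{\ell-1}$. Label the points of each block by $\F_p$ so that $z$ adds $1$. Since $G$ centralises $z$, it now lies in $P_\ell$, and $z$ has height $(\ell-1,0)$.

For (ii), note that if $g$ is trivial in the first $u-1$ factors, then so is $[g,h]$ for every $h$. Lemma \ref{Bracket} with $\beta=0$ shows that each $\cD_{u,i}(H)$ is a down-set. The general case of that lemma shows that the sequence is closed.
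\end{proof}

Define
$$\Delta:=\max_{H\text{ full}}\ \sum_{u,i}|\cD_{u,i}(H)^+\setminus\cD_{u,i}(H)|.$$
By Proposition \ref{Total},
\begin{equation}\label{Delta}
\Delta\ll\frac n{p\sqrt k},\qquad\text{and}\qquad\Delta\le(1+o(1))\frac n{p\sigma\sqrt{2\pi k}}\ \text{ for fixed }p\text{ as }k\to\infty.
\end{equation}

\begin{Lemma}\label{Near}
Let $H$ be full, and let $1\ne x\in P$ satisfy $|H:H\cap H^x|\le p^K$. If $x$ has height $(u,i,\alpha)$, then $\alpha\in\cD_{u,i}(H)^+$.
\end{Lemma}
\begin{proof}
The subgroup $H_1:=\{h\in H:x^{-1}hx\in H\}$ has index at most $p^K$ in $H$. The same holds for the projections of these groups to $P_{\ell_u}$. By (H1), the projection of $H_1$ lacks at most $K$ of the heights $(j,0)$. Let $j<i$ be any other index with $\alpha_j\ge1$, and choose $h\in H_1$ whose projection has height $(j,0)$. Then $[x,h]\in H$, and $[x,h]$ has height $(u,i,\alpha-e_j)$ by Lemma \ref{Bracket}. So at most $K$ lower covers of $\alpha$ lie outside $\cD_{u,i}(H)$.
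\end{proof}

\subsection{The proof of Theorem \ref{pTheorem}}
For $H\le G\le P$, write
$$X(H,G):=\{x\in P:H^x\le G\}.$$
We first find a subgroup $H$, from a short list, for which $X(H,G)$ is not much larger than $H$. We then count the groups $G$ that share a given $H$.

\begin{Proposition}\label{Finger}
There is a family $\mathcal H$ of subgroups of $P$, with $\log_p|\mathcal H|\ll n^2/(p^2k^{5/4})$, such that every full $G\le P$ contains some $H\in\mathcal H$ with $|X(H,G)|\le p^\Delta|H|$.
\end{Proposition}
\begin{proof}
Start with a full subgroup $H\le G$ generated by $\sum_u\ell_u$ elements. Note that
$$\sum_u\ell_u\le\frac{nk}{p^k}\ll\frac n{pk^{5/4}}.$$
We enlarge $H$ in two stages.

\smallskip
\noindent\emph{Stage 1.} While some $g\in G$ satisfies $|\langle H,g\rangle:H|>p^{K^2/2}$, replace $H$ by $\langle H,g\rangle$. Since $\log_p|P|\le n/(p-1)$, there are $O(n/(pk^{3/2}))$ steps.

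We claim that now $\cD_{u,i}(G)\subseteq\cD^{++}$ for all $u$ and $i$, where $\cD:=\cD_{u,i}(H)$. Suppose that $g\in G$ has height $(u,i,\alpha)$ with $\alpha\notin\cD^{++}$. Then $\alpha$ has more than $K$ lower covers outside $\cD^+$, and each of these has more than $K$ lower covers outside $\cD$. A vector arises in this way at most twice, so more than $K^2/2$ vectors below $\alpha$ lie outside $\cD$. They all belong to the down-set $\cD_{u,i}(\langle H,g\rangle)$. By (H1), the element $g$ could have been used in a further step. This contradiction proves the claim.

By (H1) and two applications of Proposition \ref{Total}(i), we conclude that
\begin{equation}\label{index}
\log_p|G:H|\ll\frac n{p\sqrt k}.
\end{equation}

\noindent\emph{Stage 2.} While some $x\in X(H,G)$ satisfies $|H:H\cap H^x|>p^{K/2}$, replace $H$ by $\langle H,H^x\rangle$. Each step keeps $H$ inside $G$ and multiplies its order by more than $p^{K/2}$. By \eqref{index}, there are $O(n/(pk^{5/4}))$ steps.

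\smallskip
The final subgroup $H$ is determined by the numbers of steps and a sequence of $O(n/(pk^{5/4}))$ elements of $P$. Thus the family $\mathcal H$ of all possible outcomes has the required size.

Finally, let $x\ne y$ lie in $X(H,G)$. As Stage 2 has ended, $|H:H\cap H^x\cap H^y|\le p^K$. Hence $|H^y:H^x\cap H^y|\le p^K$, that is, $|H:H\cap H^{xy^{-1}}|\le p^K$. By Lemma \ref{Near} and (H1), the elements $xy^{-1}$ have at most $\log_p|H|+\Delta$ heights. The result follows from (H2).
\end{proof}

\begin{Lemma}\label{Over}
For each $H\le P$, at most $(\Delta+1)p^{(\Delta+1)^2/4}$ subgroups $G$ satisfy $H\le G\le P$ and $|X(H,G)|\le p^\Delta|H|$.
\end{Lemma}
\begin{proof}
Since $G\subseteq X(H,G)$, we have $|G:H|=p^a$ with $0\le a\le\Delta$. Fix $a$, and consider the following random process, which does not depend on $G$. Start with $J:=H$, and repeatedly replace $J$ by $\langle J,g\rangle$, where $g$ is uniformly random in $N_P(J)$. Stop when $|J:H|\ge p^a$, or after $a$ steps.

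Let $G$ be one of the groups to be counted, and suppose that $H\le J<G$. The set $X(H,G)$ is a union of at most $p^{\Delta-a}$ left cosets of $G$, and it contains $N_P(J)$. Hence $|N_P(J):N_G(J)|\le p^{\Delta-a}$. Also $N_G(J)>J$, because $G$ is a $p$-group. So the next element $g$ lies in $G\setminus J$ with probability at least $p^{a-\Delta}/2\ge p^{a-\Delta-1}$.

The process therefore ends at $G$ with probability at least $p^{-a(\Delta+1-a)}\ge p^{-(\Delta+1)^2/4}$. These events are disjoint for distinct $G$, and summing over $a$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pTheorem}]
There are at most $2^n$ possible lists of orbit lengths, and each subgroup has at most $n!$ conjugates. For large $k$, Lemma \ref{Full}(i), Proposition \ref{Finger} and Lemma \ref{Over} give
$$\log f_p(n,k)\le\left(\frac{\Delta^2}4+O(\Delta+1)+O\Bigl(\frac{n^2}{p^2k^{5/4}}\Bigr)\right)\log p+O(n\log n),$$
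where $\Delta$ now denotes the largest value over all the lists. Since
\begin{equation}\label{const}
\frac14\left(\frac n{p\sigma\sqrt{2\pi k}}\right)^2\log p=\gamma_p\frac{n^2}{\log(p^k)}
\end{equation}
and $n\ge p^k$, both parts follow from \eqref{Delta} when $k$ is large.

For bounded $k$, Part (ii) is immediate. A Sylow $p$-subgroup of $\Sym(n)$ has order $p^N$ with $N\le n/(p-1)$, and so has at most $p^{N^2}$ subgroups.
\end{proof}

\section{The proof of Theorem \ref{Main}}
Choose a prime $p$ for which $n_p$ is largest, and write $n=p^kv$ with $p\nmid v$. We give one bound for use when $v$ is small, and another for use when it is large.

\begin{Proposition}\label{Small}
We have $\log f(n)\le\log f_p(n,k)+O(vn(\log n)^2)$.
\end{Proposition}
\begin{proof}
Let $G$ be transitive of degree $n$, and let $Q$ be a Sylow $p$-subgroup of $G$. In any transitive action of $G$ of degree $s$, each $Q$-orbit has length divisible by $s_p$. In particular, $Q$ is one of the groups counted by $f_p(n,k)$.

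Consider the series in Lemma \ref{Series}. The group $Q$ covers every factor which is a $p$-group. Since $s_j$ divides $n$, it has at most $v$ orbits on the cosets of a subgroup of index $s_j$. By Lemma \ref{Maschke}, the other abelian factors need $O(v\sum_j\log r_j)=O(v\log n)$ module generators in all. Allowing for the nonabelian factors, $G$ is generated by $Q$ and $O(v\log n)$ further permutations.
\end{proof}

\begin{Proposition}\label{Large}
If $v\ge2^{\sqrt{\log n}}$, then $\log f(n)\ll n^2/(\log n)^2$.
\end{Proposition}
\begin{proof}
Let $G$ be transitive of degree $n$. Let $M\le U\uparrow_H^G$ be an abelian factor at level $j$ in Lemma \ref{Series}, of characteristic $q$. By Lemma \ref{Maschke} with $Q=1$, it is generated by $s_j\dim U$ elements. So the levels with $s_j<n/\sqrt v$ need $O(n\log n/\sqrt v)$ generators in all.

Suppose that $s_j\ge n/\sqrt v$. The choice of $p$ gives $n/n_q\ge v$, and so $s_j/(s_j)_q\ge\sqrt v$. By Theorem \ref{Coprime} and Lemma \ref{Maschke}, $M$ is generated by at most $\varepsilon s_j\dim U$ elements, where $\varepsilon:=\exp(-c(\log\sqrt v)^{1/8})$. Since $\sum_js_j\log r_j\le\sum_js_{j+1}\le2n$, these levels need $O(\varepsilon n)$ generators in all.

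The hypothesis on $v$ now shows that $G$ is generated by $O(n/(\log n)^3)$ elements. There are $n!\le2^{n\log n}$ choices for each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
For (i), Proposition \ref{Large} allows us to assume that $v<2^{\sqrt{\log n}}$. Then $\log(p^k)=(1+o(1))\log n$, and Proposition \ref{Small} gives
$$\log f(n)\le\log f_p(n,k)+n^{1+o(1)}.$$
Choose $p_0$ so that $C(\log p)^2/p^2\le\gamma_2$ for all $p>p_0$. If $p>p_0$, then Theorem \ref{pTheorem}(ii) gives the required bound. For each of the finitely many primes $p\le p_0$, the exponent $k$ tends to infinity with $n$. Theorem \ref{pTheorem}(i) then applies, and $\gamma_p\le\gamma_2$.

The upper bound in (ii) follows from Proposition \ref{Small} with $v=1$, together with Theorem \ref{pTheorem}(i). The lower bound is the case $r=1$ of Example \ref{Ex}.
\end{proof}

It remains to exhibit enough groups. The construction is a variant of that in \cite{KN}.

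\begin{Example}\label{Ex}
Fix $p$, let $k\ge3$, and let $n=rp^k$. Take $r$ disjoint copies of $\F_p^{k-1}\times\F_p$, and let $A:=\F_p^{k-1}$ act on all of them by translating the first coordinate. Write $F_d$ for the space of polynomial functions on $\F_p^{k-1}$ of degree at most $d$, and take $d:=\lfloor(k-1)(p-1)/2\rfloor$. A tuple $(\phi_1,\dots,\phi_r)\in F_d^{\,r}$ acts on the $u$th copy by $(x,y)\mapsto(x,y+\phi_u(x))$.

Translations act trivially on $F_d/F_{d-1}$, so $A$ normalises every subspace $M$ with $F_{d-1}^{\,r}\le M\le F_d^{\,r}$. As $M$ contains the tuples of constants, the $p$-group $M\rtimes A$ is transitive on each copy. Distinct subspaces give distinct groups. By the local limit theorem,
$$D:=\dim(F_d^{\,r}/F_{d-1}^{\,r})=(1+o(1))\frac n{p\sigma\sqrt{2\pi k}}\qquad\text{as }k\to\infty.$$
A space of dimension $D$ over $\F_p$ has at least $p^{\lfloor D^2/4\rfloor}$ subspaces. Hence, by \eqref{const},
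$$\log f_p(n,k)\ge(\gamma_p+o(1))\frac{n^2}{\log(p^k)}.$$
When $r=1$, all of these groups are transitive.
\end{Example}

\end{document}
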